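\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\op}{\operatorname}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\lk}{\op{lk}}
\newcommand{\Int}{\op{int}}

\title{Minimal flows, L-spaces, and embedded contact homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{2}
\maketitle

\begin{abstract}
A flow is minimal if all of its orbits are dense. We prove that a smooth
minimal vector field on a closed orientable three-manifold either generates
the suspension of a torus diffeomorphism, or is homotopic to the Reeb field of
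a contact structure whose class in embedded contact homology is not in the
image of the $U$ map. No invariant volume form is assumed.

It follows that no L-space carries a smooth minimal flow. This excludes
infinitely many hyperbolic three-manifolds, and the case of $S^3$ is the
Gottschalk conjecture for smooth flows. It also follows that on any closed
orientable three-manifold, smooth minimal flows occupy finitely many homotopy
classes and satisfy Thurston's Euler class inequality. The proof uses the index
$J_0$ to bound the genus of certain holomorphic curves uniformly over a
degenerating family of Reeb flows.
\end{abstract}

\tableofcontents

\section{Introduction}

We first recall the dynamical problem and the part of embedded contact homology
that bears on it. We then state the results and outline the proof.

\subsection{Minimal flows}

A vector field on a closed manifold is {\bf minimal} if every orbit is dense.
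The standard examples in dimension three are suspensions of minimal
diffeomorphisms of $T^2$, and horocycle flows. The latter exist on some
homology spheres, such as the Brieskorn sphere $\Sigma(2,3,7)$. Gottschalk
\cite{got} asked which manifolds carry minimal flows, and in particular whether
$S^3$ does. Smale \cite{smale} posed the question for smooth flows on $S^3$.

Closed orbits cannot decide the matter, since every closed three-manifold has a
smooth nonsingular flow without them \cite{kup}. The results obtained with
holomorphic curves all assume a conservation law. Reeb flows have closed orbits
\cite{tw}, and so do the flows of stable Hamiltonian structures, except
possibly on torus bundles \cite{wh}. Fish and Hofer \cite{fh} proved that the
flow on a compact regular energy level in $\R^4$ is not minimal, and likewise
for Hamiltonian structures that are exactly cobordant to certain contact
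manifolds. Cristofaro-Gardiner and Prasad \cite{cgp} found many closed
invariant sets for Reeb flows with torsion Chern class. A solution for $S^3$
was announced in the preprint \cite{vij}, which we do not use; the later paper
\cite{fh} treats that case as open.

\subsection{Embedded contact homology}

We use $\Z/2$ coefficients. For a closed connected contact three-manifold
$(Y,\xi)$, oriented by $\xi$, the group $ECH(Y,\xi,0)$ is the homology of a
complex generated by certain nullhomologous sets of Reeb orbits. It has an
endomorphism $U$ of degree $-2$. The empty set is a cycle, and its class
$c(\xi)$ is the {\bf contact class}. Taubes \cite{taubes} identified ECH,
together with $U$, with the monopole Floer homology $\check{HM}(-Y)$ of
\cite{km}.

Hutchings \cite{ir} graded ECH by homotopy classes of plane fields, extended the
index inequality to cobordisms, and introduced an index $J_0$ that bounds the
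genus of holomorphic curves. That bound is a main ingredient of \cite{wh} and
\cite{cgp}. Here we apply it to flows with no symplectic structure at all.

\subsection{Results}

\begin{theorem}
\label{thm:main}
Let $X$ be a smooth minimal vector field on a closed connected orientable
three-manifold $Y$. Then at least one of the following holds.
\begin{description}
\item{(a)} Up to a time change, $X$ is the suspension of a diffeomorphism of
$T^2$.
\item{(b)} There is a cooriented contact structure $\xi$ on $Y$, whose Reeb
fields are homotopic to $X$ through nowhere vanishing fields, such that
\[
c(\xi)\notin U\big(ECH(Y,\xi,0)\big).
\]
\end{description}
\end{theorem}

In (b) the orientation induced by $\xi$ is not prescribed.

\subsubsection{L-spaces}

An {\bf L-space} is a rational homology sphere whose reduced monopole Floer
homology vanishes. This does not depend on the orientation, and it agrees with
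the Heegaard Floer definition \cite{klt}.

\begin{corollary}
\label{cor:L}
Every smooth flow on an L-space has a nonempty proper closed invariant set.
\end{corollary}

L-spaces include $S^3$ and its quotients \cite{km}, and the double branched
covers of alternating knots \cite{os}. They also include all large integer
surgeries on the $(-2,3,7)$ pretzel knot \cite{kmos}. Thus infinitely many
closed hyperbolic three-manifolds have no smooth minimal flow.

\subsubsection{Homotopy classes}

\begin{corollary}
\label{cor:finite}
Let $Y$ be a closed connected orientable three-manifold.
\begin{description}
\item{(a)} Only finitely many homotopy classes of nowhere vanishing vector
fields on $Y$ contain a smooth minimal field.
\item{(b)} If $X$ is smooth and minimal, then
$|\langle e(TY/\R X),[F]\rangle|\le 2g-2$ for every closed connected oriented
surface $F\subset Y$ of genus $g\ge 1$.
\end{description}
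\end{corollary}

Both corollaries are known with taut foliations in place of minimal flows
\cite{kmos,kmc,norm}. The analogue of Theorem~\ref{thm:main}(b) for taut
foliations on rational homology spheres is due to Lin \cite{lin}. We do not
know whether every minimal flow is transverse to a taut foliation. We also make
no claim about flows that are only continuous.

\subsection{Outline of the proof}

In \S\ref{sec:alt} and \S\ref{sec:two} we modify $X$ inside an arbitrarily
small ball. A finite system of linear inequalities decides between two
outcomes. Either the modified flow is a Reeb flow, or it preserves a volume and
is transverse to contact structures of both signs. The second outcome gives a
Liouville domain with disconnected boundary, and Theorem~\ref{thm:main} follows
quickly.

In the first outcome the contact forms are not controlled as the ball shrinks,
but they are all exactly cobordant to one fixed form. If the contact class of
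that form is in the image of $U$, then the cobordism contains a holomorphic
curve whose lowest point is at any prescribed height (\S\ref{sec:curves}). By
\cite{ir}, the genus of this curve and its intersections with another such
curve are bounded independently of the ball. In \S\ref{sec:cover} we show that
a curve of bounded genus with a lowest point covers a transverse square of
definite size. A closed orbit of the modified flow crosses this square very
many times, which contradicts the intersection bound (\S\ref{sec:proof}).

Several ideas come from elsewhere. Playing a descending family of curves
against an intersection bound is the strategy of Fish and Hofer \cite{fh}.
Curves without negative ends and of bounded complexity appear in Hutchings's
appendix to \cite{lw}. Our inequalities are close to the twisted surfaces of
contact of Oertel and \'Swi\k{a}tkowski \cite{osw} and to the admissibility
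condition for flow-spines in \cite{iikn}, and the duality is in the spirit of
\cite{sch,sul}. We also use Thurston's foliations with holes \cite{thu},
Giroux's elimination lemma \cite{gir}, and Ahlfors's method of counting faces
\cite{ahl}.

\section{A linear alternative}
\label{sec:alt}

\subsection{Statement of the result}

If $X$ has a global cross-section, then it is the suspension of a surface
diffeomorphism without periodic points, and the surface is a torus
\cite{fuller}. So from now on {\em we assume that $X$ is smooth and minimal and
has no global cross-section.} Fix an orientation of $Y$.

Since $X$ has no closed orbit, there is a chart
$\{(z,x)\in\C\times\R : |z|^2+x^2<16\}$ in which $X=\partial_x$. Let $O_r$
denote the open ball of radius $r$ in this chart.

\begin{definition}
Let $0<\epsilon<1$. A smooth vector field $R$ is {\bf $\epsilon$-admissible}
if $R=X$ outside a compact subset of $O_\epsilon$, if $dx(R)=1$ on
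$O_\epsilon$, and if $R$ spans the kernel of a nowhere vanishing exact $2$-form
$\omega$.
\end{definition}

We choose the sign so that $\omega$ is the contraction of $R$ with a positive
volume form. Then $R$ preserves that volume form. Linear interpolation shows
that $R$ is homotopic to $X$.

\begin{lemma}
\label{lem:long}
Let $\Delta$ be an open disc transverse to $X$ and let $N>0$. If $\epsilon$ is
small, then every closed orbit of every $\epsilon$-admissible field meets
$\Delta$ in more than $N$ points.
\end{lemma}

\begin{proof}
Such an orbit must enter $O_\epsilon$ and must leave it. As $X$ has no closed
orbit, the time needed to return tends to infinity as $\epsilon\to0$. By
minimality, all sufficiently long $X$-orbit segments meet $\Delta$ more than
$N$ times.
\end{proof}

\begin{theorem}
\label{thm:alt}
For every sufficiently small $\epsilon$, one of the following holds.
\begin{description}
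\item{(i)} There is a contact form $\lambda$, of either sign, with
$\lambda(X)>0$, whose Reeb field is a positive multiple of an
$\epsilon$-admissible field.
\item{(ii)} Some $\epsilon$-admissible field is transverse to both a positive
and a negative contact structure.
\end{description}
\end{theorem}

The proof occupies this section and the next.

\subsection{Discs and chords}
\label{sec:discs}

Let $D\subset\{x=0\}$ be a closed disc containing the origin in its interior.
Every $X$-orbit meets a slightly smaller disc with uniformly bounded gaps. A
{\bf chord} is an $X$-orbit segment that meets $D$ exactly in its two
endpoints. It is a {\bf boundary chord} if both endpoints are on $\partial D$.

In the plane $\{x=0\}$, the pairs of distinct points on a common orbit form an
immersed surface in a $4$-manifold, and the triples form one in a $6$-manifold.
By multijet transversality, a small perturbation of $\partial D$ therefore
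makes $D$ {\bf generic}. This means that there are finitely many boundary
chords, that their endpoints are all distinct, and that the holonomy along each
carries $\partial D$ to a curve transverse to $\partial D$.

These endpoints cut $\partial D$ into finitely many arcs; if there are none,
cut at one arbitrary point. The chords starting on one arc sweep out a
rectangle, and so do the chords ending on it. The sides of these rectangles
consist of chords that start or end at cut points. Hence the initial points of
the chords that meet $\partial D$ form a finite graph in $D$. The other chords
form finitely many connected families, which we call {\bf sectors}.

Now take $D\subset O_\epsilon$ generic. Near the final point of each boundary
chord, isotope $\partial D$ so that it runs along the holonomy image of
$\partial D$ for a short closed interval, in the same direction, and meets that
image nowhere else. The boundary chords then fill finitely many disjoint {\bf
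bands}, and there are still finitely many sectors. Choose a box
$B=D\times[-\delta,\delta]\subset O_\epsilon$. Let $\mc{T}$ be the union of the
bands with $\partial D\times[-\delta,\delta]$. It deformation retracts to a
graph $G$, made of $\partial D$ and the middle chord of each band.

A chord in a sector can be closed up in $\Int B$ to a loop in
$Y\setminus\mc{T}$ whose homology class depends only on the sector. Choose such
a loop $c_i$ for each sector. We take it embedded, tangent to $X$ outside a
compact subset of $\Int B$, and with $dx>0$ along it in $B$. A thin tube around
$c_i$ is foliated by loops with the same properties. Pulling back a bump form
from the disc of leaves gives a closed $2$-form $\eta_i$, Poincar\'e dual to
$c_i$, whose kernel is tangent to these loops.

\begin{lemma}
\label{lem:omega}
There is an $\epsilon$-admissible field that equals $X$ outside a compact
subset of $\Int B$.
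\end{lemma}

\begin{proof}
Every point of $Y$ lies on an embedded loop that is tangent to $X$ outside a
compact subset of $\Int B$ and has $dx>0$ in $B$. Summing finitely many of the
associated $2$-forms gives a nowhere vanishing closed form with the required
kernel. We can make it exact by adding nonnegative multiples of the $\eta_i$,
provided that the $[c_i]$ positively span $H_1(Y;\R)$.

Suppose they do not. Then there is a closed, non-exact $1$-form $\nu$ that
vanishes near $B$ and is nonnegative on each $c_i$. By continuity its integral
is nonnegative on every orbit segment with ends in $\Int D$. If all these
integrals vanish, integration along orbits from $\Int D$ defines a primitive of
$\nu$, which is impossible. So some sector has positive integral. Every orbit
passes through this sector with bounded gaps. Averaging $\nu$ along the flow
for a long time therefore gives a closed form that is positive on $X$. Then $X$
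has a global cross-section \cite{sch}, contrary to our assumption.
\end{proof}

Let $\omega_0$ be the resulting exact form. The holonomy along each band
preserves $\omega_0$, the curve $\partial D$, and its orientation. So we can
choose coordinates $(\rho,\theta)$ near $\partial D$, with $D=\{\rho\le1\}$ and
$\omega_0=d\rho\wedge d\theta$, in which the holonomy near each chord of $G$ is
a translation in $\theta$. Orient the chords of $G$ by $X$, and its other edges
by $\partial_\theta$.

\subsection{The alternative}

\begin{proposition}
\label{prop:LP}
Either Theorem~\ref{thm:alt}(i) holds with a positive contact form, or there is
a class $w\in H_2(Y,G;\Z)$ such that $w\cdot c_i\ge0$ for all $i$ and
$-\partial w$ is a nonnegative combination of edges involving at least one
chord.
\end{proposition}

\begin{proof}
For $w\in H_2(Y,G;\R)$ let $\partial_ew$ be the coefficient of the edge $e$ in
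$\partial w$. By Tucker's form of the Farkas lemma, one of the following holds.
\begin{description}
\item{(1)} Some $w$ has $\partial w\neq0$, all $\partial_ew\le0$, all
$w\cdot c_i\ge0$, and $\int_w\omega_0\ge0$.
\item{(2)} There are $a_0,a_i\ge0$ and $b_e>0$ such that for all $w$,
\[
a_0\int_w\omega_0+\sum_ia_i\,w\cdot c_i=\sum_eb_e\,\partial_ew.
\]
\end{description}

In case (1), $\partial w$ involves a chord. Otherwise it is a negative multiple
of $\partial D$, and exactness gives $\int_w\omega_0<0$. After dropping the
condition on $\omega_0$ the inequalities are rational, so they have an integral
solution whose boundary involves a chord.

In case (2), the form $a_0\omega_0+\sum a_i\eta_i$ vanishes on $H_2(Y)$, so it
has a primitive $\beta$. The cochain $e\mapsto b_e-\int_e\beta$ vanishes on the
cycles of $G$ that bound in $Y$. After adding a closed form to $\beta$ we
therefore have $\int_e\beta>0$ for every $e$. Adding a small multiple of a
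primitive of $\omega_0$ and rescaling, we may assume $a_0=1$. Add an exact
form, keeping the edge integrals, so that $\beta(\partial_\theta)>0$ on
$\partial D$ and the ends of the bands have very small $\beta$-length. Since
$\beta$ is closed on the bands, it then has positive integral on every boundary
chord. By compactness there are $c>0$ and a collar $A$ of $\partial D$ in $D$
such that every chord with both ends in $A$ has integral greater than $c$. We
take $A$ so thin that $d\beta=d\rho\wedge d\theta$ on $A\times[-\delta,\delta]$.

Let $\kappa>0$ be small. Let $\chi(\rho)$ decrease from $1$ to $0$ on
$[1-\kappa,1]$, and extend it by $1$ over the rest of $D$. Let $k(x)\ge0$ be
even, supported in $[-\kappa,\kappa]$, and of integral $1$. Put
$\beta_N=\beta+N\chi k\,dx$. The kernel of $d\beta_N$ is spanned by an
admissible field $R_N$. In the ring $\{1-\kappa\le\rho\le1,\ |x|\le\kappa\}$,
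\[
R_N=\partial_x+N|\chi'|k\,\partial_\theta,
\]
and elsewhere $R_N$ does not depend on $N$ or $\kappa$.

Consider a path whose velocity $V$ is at each time a convex combination of $X$
and $R_N$. Its crossings of $D$ cut it into pieces of bounded duration. In the
ring, the $\partial_\theta$ component of $V$ contributes nonnegatively to
$\int\beta_N$. So a piece with both ends in $A$ has integral at least
$c-O(\kappa)$, and any other piece has integral at least $N/2-O(1)$. The
constants do not depend on $N$. Fix $\kappa$ small and $N$ large. Then there
are $c',T>0$ such that $\int(\beta_N(V)-c')\,dt>0$ for all such paths of
duration at least $T$.

Let $f(y)$ be the infimum of this integral over all such paths ending at $y$.
Only durations in $[0,T]$ matter, so $f$ is an infimum of uniformly Lipschitz
functions. Prolonging paths shows that $df(V)\le\beta_N(V)-c'$ almost
everywhere, for $V=X$ and $V=R_N$. After mollifying $f$, the form
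$\lambda=\beta_N-df$ is positive on both fields. Since $R_N$ spans the kernel
of $d\lambda$, this is the required contact form.
\end{proof}

\section{Contact structures of both signs}
\label{sec:two}

We now assume that Theorem~\ref{thm:alt}(i) fails and prove (ii).

\begin{definition}
A {\bf positive partial section} for $R$ consists of:
\begin{itemize}
\item A nonempty link $Z$ of closed orbits. Its components have disjoint
neighborhoods with cylindrical coordinates $t,\phi\in\R/\Z$ and $r<2$, in which
$dt\wedge dr\wedge d\phi>0$ and $R$ is a positive multiple of
$\partial_t+c\,\partial_\phi$ for a constant $c>0$.
\item A compact surface $P$ transverse to $R$, properly embedded in
$M=Y\setminus\{r<1\}$, which meets each boundary torus in one curve isotopic to
$\{\phi=0\}$.
\end{itemize}
A {\bf negative} partial section is a positive one for the opposite orientation
of $Y$.
\end{definition}

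\subsection{Two partial sections}

\begin{proposition}
\label{prop:sections}
Some $\epsilon$-admissible field has both a positive and a negative partial
section.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:LP} with both orientations of $Y$. We obtain
classes $w^\pm$ with $w^\pm\cdot c_i\ge0$ and $\partial w^\pm=\pm z^\pm$. Both
cycles $z^\pm$ run forward along at least one chord and backward along none.
Along $\partial D$, the cycle $z^\pm$ runs in the direction
$\mp\partial_\theta$.

{\em Step 1: links.} In each band take as many parallel chords near the middle
as the coefficient of $z^-$ prescribes. They enter
$\partial D\times[-\delta,\delta]$ at angles $p_j$ and leave it at angles
$q_j$. Lift these angles to increasing sequences indexed by $j\in\Z$, and join
them by the strands
\[
\theta_j(x)=p_j+(q_j-p_j)\psi(x).
\]
Here $\psi$ goes from $0$ near $-\delta$ to $1$ near $\delta$, with
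$\psi(0)=1/2$ and $\psi'>0$ wherever $0<\psi<1$. This defines an embedded link
$Z^-\subset\mc{T}$. After shifting the index of $q$, it is homologous in
$\mc{T}$ to $z^-$. The signed number of strands passing any angle is then
nonnegative. Since both sequences increase, all strands passing one angle go
the same way, and so $q_j>p_j$ for all $j$. Construct $Z^+$ likewise from other
chords, with $q_j<p_j$. Then $\pm Z^\pm$ bounds a chain, still denoted $w^\pm$,
that meets each $c_i$ nonnegatively.

The links $Z^+$ and $Z^-$ are disjoint. To see this, let a prime denote a small
pushoff toward decreasing $\rho$. Each pushoff is homologous in
$Y\setminus\mc{T}$ to a sum of loops $c_i$. Hence
\[
\lk(Z^+,{Z^-}')\ge0\ge\lk({Z^+}',Z^-).
\]
At every crossing on $\mc{T}$, the strand of $Z^-$ passes that of $Z^+$ in the
direction $+\partial_\theta$. So moving $Z^-$ outward through $Z^+$ raises the
linking number by one at each crossing. By the displayed inequalities there are
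no crossings.

{\em Step 2: the flow.} Push both links to $\rho=\rho_0=1-\eta$, with $\eta$
small, and let $0<a\ll\eta$ be much smaller than the angular distances between
strands. Let $r_j$ be the distance in the $(\rho,\theta)$ plane to
$(\rho_0,\theta_j(x))$. Let $\chi(r)$ decrease from $1$ to $0$ on $[a,2a]$.
Let $k(r)$ satisfy $k'=r$ on $[0,a]$, $k'>0$ on $(0,2a)$, and $k=0$ on
$[2a,\infty)$. Summing over the strands of both links, put
\[
H=\sum_j\theta_j'(x)\big((\rho-\rho_0)\chi(r_j)-k(r_j)\big).
\]
Let $R$ be the field of Lemma~\ref{lem:omega} plus
$H_\rho\partial_\theta-H_\theta\partial_\rho$. It spans the kernel of
$\omega_0-dH\wedge dx$, so it is admissible. It moves the discs $\{r_j\le a\}$
rigidly, and so does the holonomy along the bands. Thus $Z^\pm$ consists of
closed orbits, and $R$ is linear on the surrounding tubes. For $\rho>\rho_0$
and $|\theta-\theta_j|\le a$,
\begin{equation}
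\label{eqn:wall}
R(\theta-\theta_j)=-\theta_j'\left(1-\chi
-\frac{(\rho-\rho_0)^2}{r_j}\chi'+\frac{\rho-\rho_0}{r_j}k'\right),
\end{equation}
and the expression in parentheses is strictly positive.

{\em Step 3: a monotone function on the box.} We treat $Z^+$; reversing the
orientation of $Y$ gives the case of $Z^-$. Let $M$ be the complement of the
open tube of radius $a/2$ around $Z^+$. Intersection with $w^+$ is a class
$w\in H^1(M;\Z)$ equal to $1$ on each meridian.

Let $f$ go from $0$ to $1$, with $f'>0$ exactly on $(-a/4,a/4)$. Define
$h:B\cap M\to\R/\Z$ by $h=f(\theta-\theta_j)$ on the {\bf walls}
$\{\rho>\rho_0,\ |\theta-\theta_j|\le a/4\}$ of the strands of $Z^+$, and by
$h=0$ elsewhere. By \eqref{eqn:wall}, $Rh\ge0$, and $Rh>0$ at the points of
$\{x=0\}$ where $h\neq0$. Since $h$ has degree one on the meridians, it extends
to a continuous map on $M$ representing $w$.

We claim that $h$ has nonnegative increment along every orbit segment from the
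top of $B$ to the next entry into $B$. If both ends lie over $\Int D$ and off
the walls, close up the segment in $B$ avoiding the walls. The increment is
then some $w^+\cdot c_i\ge0$. A segment with an end on a wall belongs to a
connected family near a band on which the holonomy is a translation. On this
family $h$ has equal values at the two ends, so the increment is a constant
integer. The family contains segments of the first kind, so this integer is
nonnegative. Every remaining segment is a limit of those already treated. This
proves the claim.

{\em Step 4: the surface.} Pass to the infinite cyclic cover, where $h$ is
real-valued, and let $\varphi^t$ be the flow of $R$. Let $B'\subset B$ be
obtained by deleting $\{\rho>1-\eta/2\}$ and $\{|x|>\delta/2\}$. There is a $T$
such that every orbit segment of duration $T$ contains a full passage through
$B'$. Choose a continuous $p:M\to[0,\infty]$ that is zero on $B'$ and infinite
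outside $\Int B$. Set
\[
u(y)=\max_{t\ge0}\,(h-p)(\varphi^{-t}y).
\]
By Step 3, only $t\le T$ matters, and $u=h$ on $B'$. So $u$ is continuous,
nondecreasing along orbits, and descends to a map $M\to\R/\Z$ representing $w$.
If $u$ is constant on an orbit segment of duration $T$, then it is zero there.

Let $\bar u$ be the average of $u\circ\varphi^t$ over $[0,T]$. By compactness,
$u\circ\varphi^T-u$ has a positive lower bound on $\bar u^{-1}[1/4,3/4]$. Hence
after replacing $u$ by a close smooth approximation, $R\bar u>0$ on
$P=\bar u^{-1}(1/2)$. On each boundary torus, $\partial P$ consists of parallel
curves that the linear flow crosses in the same direction. There is only one,
since $w=1$ on the meridian. Choose the coordinate $\phi$ so that $[d\phi]=w$
on the torus. Then $c>0$.
\end{proof}

\subsection{A foliation with holes}

\begin{lemma}
\label{lem:holes}
There are disjoint flow boxes $Q_1,\ldots,Q_k$ for $X$, with $k\ge1$, compact
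sets $C_i\subset\Int Q_i$, and a smooth foliation of $Y\setminus\bigcup C_i$
transverse to $X$, with the following properties. The boxes miss the origin,
the leaves near the origin are $\{x=\mathrm{const}\}$, and the top and bottom
of each box lie in leaves.
\end{lemma}

\begin{proof}
Near an orbit segment, a foliation transverse to $X$ is given by a function $F$
with $XF>0$. So a foliation given near the two ends extends along the segment.
Next let $\Pi$ be an embedded rectangle swept out by orbit segments. Suppose a
foliation is given near $\partial\Pi$, with the top and bottom edges in leaves.
It has a first integral $F$ near $\partial\Pi$ with $XF>0$, which is larger on
the top edge than on the bottom edge. This extends to a neighborhood of $\Pi$
with $XF>0$.

Take a generic disc $D_0$, and start with $\{x=\mathrm{const}\}$ near $D_0$.
Extend along the chords that start or end at cut points. Then extend over
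slight truncations of the rectangles of \S\ref{sec:discs}, shrinking
neighborhoods as needed. What remains lies over a compact part of the sectors.
Triangulate that part, and extend over the vertices and then over the edges.
The boxes lie over the triangles.
\end{proof}

\subsection{From a partial section to a contact structure}

The next proposition, applied with both orientations to the field of
Proposition~\ref{prop:sections}, completes the proof of Theorem~\ref{thm:alt}.

\begin{proposition}
\label{prop:contact}
If $\epsilon$ is small, then every $\epsilon$-admissible field $R$ with a
positive partial section is transverse to a positive contact structure.
\end{proposition}

We need one local fact. Let $P$ be transverse to $R$, and oriented by $R$. Let
$y$ be the flow time from $P$. A plane field transverse to $R$ is the kernel of
$dy+b_y$, for $1$-forms $b_y$ on $P$. It is a positive contact structure
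exactly when
\begin{equation}
\label{eqn:contact}
db_y+\dot b_y\wedge b_y>0.
\end{equation}
The {\bf characteristic field} is the vector field dual to $b=b_0$ under an
area form. By \eqref{eqn:contact} it has positive divergence at its zeros, so
it has no sinks. The graph $y=g$ of a small function is again transverse to
$R$, and on it the form $b$ is replaced by $b_g+dg$. The following is Giroux's
elimination lemma \cite{gir}. We include a proof because we need the new
surface to be such a graph.

\begin{lemma}
\label{lem:elim}
Suppose a trajectory of the characteristic field runs from a nondegenerate
source $e$ to a nondegenerate saddle $h$. Then $e$ and $h$ can be removed,
without creating zeros, by passing to graphs of small functions supported near
this trajectory.
\end{lemma}

\begin{proof}
We use cutoffs $\chi(v)\in[0,1]$, equal to $1$ near $0$, with both the support
and $|v\chi'(v)|$ arbitrarily small.

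The linear part of $b$ at $e$ is $a(u\,dv-v\,du)+dq$, with $a>0$ and $q$
quadratic. Replacing $q$ by $tq$ gives determinant $a^2+t^2\det\op{Hess}q$,
which is positive for $t\in[0,1]$. So the graph of $-\chi(|(u,v)|)\,q$ has no
new zeros. The divergence stays positive near $e$, so by Poincar\'e--Bendixson
the trajectory still comes from $e$. The linearization at $e$ is now a multiple
of the identity, and by Sternberg's theorem the field is smoothly linearizable
there. Hence the trajectory extends past $e$ and $h$ to a smooth invariant arc.

Choose oriented coordinates in which this arc is $\{v=0\}$ and $e<h$. Write
$b_y=A\,du+F\,dv$. Along the arc $A=0$, and $f=F|_{v=y=0}$ is positive on
$(e,h)$ and negative outside $[e,h]$. Put $\Lambda f=f'+A_yf$. Then
\eqref{eqn:contact} says $A_v<\Lambda f$. Also $A_v<0$ at $e$ and $h$, since
$-A_v$ is the transverse eigenvalue. Choose a compactly supported $m(u)\ge0$
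equal to $f+\kappa$ on $[e,h]$. For small $\kappa>0$,
\begin{equation}
\label{eqn:pair}
(A_v-t\Lambda m,\ f-tm)\neq(0,0)\qquad\text{for all }t\in[0,1].
\end{equation}
Indeed, the second entry is negative outside $[e,h]$. On $[e,h]$ with
$\kappa=0$, it vanishes only if $t=1$ or $u\in\{e,h\}$, and then the first entry
is negative. On the graph of $-v\,m(u)\chi(v)$ the form is
\[
v\big(A_v-\chi\Lambda m+o(1)\big)du+\big(f-\chi m+o(1)\big)dv.
\]
This is nonzero for $v\ne0$ by \eqref{eqn:pair}. For $v=0$ it equals
$(f-m)\,dv\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contact}]
{\em Step 1: a taut foliation on $M$.} Take $\epsilon$ so small that
$O_\epsilon$ misses the boxes $Q_i$ and is foliated by $\{x=\mathrm{const}\}$.
By Lemma~\ref{lem:long} we may also assume that each component of $Z$ crosses
the interior of each $Q_i$. In $Q_i$ the foliation is a flat connection over an
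annulus adjacent to the boundary of the base disc. Puncture the base disc at a
segment of $Z$. Pull back the connection by a diffeomorphism from the punctured
disc to this annulus that is the identity near the outer boundary. We obtain a
foliation $\mc{F}$ of $Y\setminus Z$ transverse to $R$.

Near a component of $Z$ put $\nu=c\,dt-d\phi$, so that $\nu(R)=0$. A plane
field transverse to $R$ contains a unique vector field $E$ with $\nu(E)=0$ and
$dr(E)=1$. For $\mc{F}$, the flow of $E$ identifies the foliations induced on
the tori $\{r=\mathrm{const}\}$. So $\mc{F}$ is a product near $\partial M$.
Moreover each boundary torus has a closed meridional leaf, coming from the
bottom of $Q_1$.

The double of $(M,\mc{F})$ is smooth and cooriented, and it is taut by
Poincar\'e recurrence for $R$. It has no spherical leaf. Otherwise all leaves
are spheres by Reeb stability, and the leaf of $\mc{F}$ through the bottom of
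$Q_1$ closes up to a sphere in $Y$ transverse to $R$. This is impossible since
$\omega$ is exact. By Novikov's theorem \cite{nov}, the double has $\pi_2=0$.
Hence no component of $P$ is a disc, since its double would be a sphere meeting
a meridian once. By \cite{et}, the doubled foliation is $C^0$-approximated by
tight positive contact structures.

{\em Step 2: averaging on the boundary.} A foliation of a boundary torus
transverse to $R$ is directed by a unique field $V$ with $\nu(V)=1$. Its flow
$\Phi^\sigma$ preserves $\nu$, and so permutes the oriented orbits of $R$.
Therefore
\[
\tau=\frac1T\int_0^Tt\circ\Phi^\sigma\,d\sigma
\]
differs from $t$ by a function on the torus, and satisfies
\begin{equation}
\label{eqn:tau}
d\tau(R)>0,\qquad d\tau(V)=\frac{t\circ\Phi^T-t}{T}.
\end{equation}

For $\mc{F}$, the closed meridional leaf shows that $d\tau(V)\to0$ uniformly as
$T\to\infty$. The curve $\{\phi+c(\tau-t)=0\}$ is transverse to $R$ and
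isotopic to $\partial P$. Its tangent vector $V'$ with $\nu(V')=1$ has
$d\tau(V')=1/c$. So for large $T$, the difference $V'-V$ is a positive multiple
of $R$. Two isotopic cross-sections of a linear flow differ by an isotopy along
the flow lines. Cutting off this isotopy by a function of $r$, we may assume
that $\partial P$ is the above curve. The boundary orientation of $\partial P$
is given by $\nu>0$. Thus $\partial P$ is now positively transverse to $\mc{F}$.

Choose a tight positive contact structure so close to $\mc{F}$ that it is
transverse to $R$ and $b>0$ on $\partial P$. The characteristic field then
points outward along $\partial P$.

{\em Step 3: removing the sources.} Perturb the contact structure so that the
characteristic field is Morse--Smale. Suppose no trajectory from some source
ends at a saddle. Then each such trajectory exits through a boundary component
or converges to one side of an attracting closed orbit. These are open
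conditions, so all the trajectories do the same thing. They then fill a disc
bounded by that boundary component or by that closed orbit. The first
possibility contradicts Step 1, and the second contradicts tightness. So
Lemma~\ref{lem:elim} applies. Repeating, we arrange that all zeros of $b$ are
nondegenerate saddles.

{\em Step 4: inserting a full turn.} Near a saddle choose coordinates with
$b=\mu_1u\,dv+\mu_2v\,du+O(u^2+v^2)$, where $\mu_1>\mu_2>0$. Choose a metric on
$P$ that is Euclidean in these coordinates. Let $b'$ be the sum over the
saddles of $\frac12(\mu_1-\mu_2)(u\,dv-v\,du)$ times a cutoff with small
support. Put $b''=b-b'$. Then $|b'|\le(1-\kappa)|b''|$ for some $\kappa>0$, and
$db''=d{*b''}=0$ at the saddles. The loop of forms
\[
\beta_\sigma=\cos\sigma\;b''-\sin\sigma\,{*b''}+b',\qquad 0\le\sigma\le2\pi,
\]
is based at $b$. It satisfies $d\beta_\sigma>0$ at the saddles, and
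$\partial_\sigma\beta_\sigma\wedge\beta_\sigma\ge\kappa|b''|^2$ everywhere.

Let $\sigma:[0,1]\to[0,2\pi]$ be onto, with $\sigma'>0$ in the interior and all
derivatives zero at the ends. For $0\le y\le\ell$, replace $b_y$ by
$b_y-b+\beta_{\sigma(y/\ell)}$. The left side of \eqref{eqn:contact} is then at
least
\[
d\beta_\sigma+\dot b_0\wedge\beta_\sigma
+\frac{\sigma'}{\ell}\big(\kappa|b''|^2-O(\ell)|b''|\big)-O(\ell)
\ \ge\
d\beta_\sigma+\dot b_0\wedge\beta_\sigma
+\frac{\kappa\sigma'|b''|^2}{2\ell}-O(\ell).
\]
The sum of the first two terms is positive wherever $\sigma'|b''|^2=0$. So for
small $\ell$ we have a positive contact structure on $M$, still transverse to
$R$. On the copy of $P$ where $\sigma=\pi$, the new form is $-b+O(\ell)$ along
the boundary, and hence negative there.

{\em Step 5: filling the tubes.} Apply Step 2's averaging to the foliation that
the new contact structure induces on a boundary torus. By the last sentence of
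Step 4, $V$ crosses a curve isotopic to $\{\phi=0\}$ in the same direction as
$R$. So $\phi\circ\Phi^T-\phi$ is bounded below for $T\ge0$. Since $\nu(V)=1$,
equation \eqref{eqn:tau} gives $d\tau(V)>0$ for large $T$.

Extend $\tau$ to a collar in $M$ so that $d\tau(E)=0$. There the contact
structure is the kernel of $d\tau-A\nu$, with $A=d\tau(V)>0$ on the torus, and
the contact condition is $dA(E)>0$. Extend $\tau-t$ slightly into the tube and
cut it off by a function of $r$. This preserves $d\tau(R)>0$. Extend $E$ by the
equations $d\tau(E)=\nu(E)=0$ and $dr(E)=1$. Since $A>0$ on the torus, we can
extend $A$ so that $dA(E)>0$ and $A$ is a small multiple of $r^2$ near $r=0$.
Then $d\tau-A\nu$ is a smooth positive contact form on the tube, and it is
positive on $R$.
\end{proof}

\section{Holomorphic curves with a lowest point}
\label{sec:curves}

\subsection{Existence}

In this section $W=\R\times Y$ is the completion of an exact symplectic
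cobordism between two contact forms on $Y$, and $s$ is the $\R$ coordinate.

\begin{proposition}
\label{prop:tip}
Suppose $c(\xi)$ is in the image of $U$. Then there are $A>0$, a contact form
$\lambda_+$ for $\xi$ whose orbits of action at most $A$ are nondegenerate, and
a cylindrical almost complex structure $J_+$, with the following property. Let
$W$ have positive end $(Y,\lambda_+)$, let $J$ be compatible with the
symplectic form and equal to $J_+$ on the positive end, and let $s_0\in\R$.
Then there is a simple irreducible $J$-holomorphic curve $C$, with no negative
ends and with positive ends of total action less than $A$, such that
$\min_Cs=s_0$.
\end{proposition}

We use the Seiberg--Witten equations on $W$ as set up by Hutchings and Taubes
\cite{cc2}, with large parameter $r$ and small generic perturbations. Let
$\alpha$ be the component of the spinor whose zero set approximates a
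holomorphic curve. Call a solution on $Y$ {\bf low} if its energy is less than
$2\pi A$. Assume that the data on the ends are nondegenerate, generic and flat
up to action $A$, in the sense of \cite[\S3]{cc2}. A small deformation achieves
this, and it does not change the filtered ECH of a nondegenerate form. The
following hold for large $r$.
\begin{description}
\item{(S1)} Low solutions are irreducible and nondegenerate. They generate a
complex isomorphic to the ECH complex in action less than $A$. The solution
$\mathfrak{c}_\emptyset$ corresponding to the empty set has $|\alpha|>1/2$, and
for every other low solution $\alpha$ has a zero. The $U$ map counts index two
instantons on $\R\times Y$ for which $\alpha$ vanishes at a base point. See
\cite[Parts I and V]{taubes} and \cite[\S3]{cc2}.
\item{(S2)} If a possibly broken instanton of index at most two has low
positive limit, then all of its limits are low. Each point where
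$|\alpha|\le1/2$ is within distance $O(r^{-1/2})$ of $\alpha^{-1}(0)$. For a
sequence of such instantons on $W$ with $r\to\infty$, a subsequence of the zero
sets converges in the local Hausdorff topology to a possibly empty holomorphic
curve, whose positive ends have total action less than $A$. See \cite[\S5 and
\S7]{cc2} and \cite[Part IV]{taubes}.
\item{(S3)} The number of index zero instantons on $W$ with both limits
$\mathfrak{c}_\emptyset$ is odd, and $\alpha$ has no zero for any of them. This
is the case of \cite[\S5]{cc2} in which the only broken holomorphic curve is
the empty one.
\end{description}

\begin{proof}[Proof of Proposition~\ref{prop:tip}]
ECH is the direct limit of its filtered versions. So we can fix $A$,
$\lambda_+$ and $J_+$ such that for all large $r$ there are low chains
$\mathfrak{x},\mathfrak{y}$ with
\begin{equation}
\label{eqn:Ux}
\partial\mathfrak{x}=0,\qquad
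U\mathfrak{x}=\mathfrak{c}_\emptyset+\partial\mathfrak{y}.
\end{equation}
The conclusion concerns only $\{s\ge s_0\}$. We may therefore alter the
negative end far below $s_0$ so that (S1)--(S3) apply.

Suppose the curve does not exist. Let $\mc{S}$ be the set of instantons on $W$
of index at most two, with low positive limit, such that $|\alpha|>1/2$ on
$\{s\le s_0\}$. We include those that are broken on the positive end. By (S1)
their negative limit is $\mathfrak{c}_\emptyset$. Convergence to an instanton
that is unbroken on the negative end is uniform on that end. So $\mc{S}$ is
open in the compactified moduli spaces.

We claim that $\mc{S}$ is also closed when $r$ is large. A limit of elements of
$\mc{S}$ has $|\alpha|\ge1/2$ on $\{s\le s_0\}$ and on any lower level. A lower
level would have both limits $\mathfrak{c}_\emptyset$. In the gauge where
$\alpha$ is a positive function the two limits coincide, so the
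Chern--Simons--Dirac functional does not drop, and the level is constant. Thus
there is no breaking on the negative end. If the limit is not in $\mc{S}$, then
$|\alpha|=1/2$ somewhere in $\{s\le s_0\}$. By (S2), the zero set lies in
$\{s>s_0\}$ and comes within $O(r^{-1/2})$ of $\{s=s_0\}$. If this happened for
arbitrarily large $r$, an irreducible component of the limiting curve would
have the required properties. This proves the claim.

Let $\varepsilon(\mathfrak{c})\in\Z/2$ count the index zero elements of
$\mc{S}$ with positive limit $\mathfrak{c}$. Counting the boundary points of
the index one part of $\mc{S}$ gives $\varepsilon\partial=0$. By (S2) and (S3),
$\varepsilon(\mathfrak{c}_\emptyset)=1$.

Now move the base point along a path from $s=+\infty$ to a point of
$\{s<s_0\}$, as in the usual proof that cobordism maps commute with $U$.
Consider the pairs consisting of an index two element of $\mc{S}$ and a point
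of the path at which $\alpha=0$. After a small perturbation of this condition
they form a $1$-manifold. It has no boundary at the lower end of the path,
where $|\alpha|>1/2$. Its other ends give $\varepsilon U=K\partial$, where $K$
counts the analogous pairs of index one. Applying $\varepsilon$ to
\eqref{eqn:Ux} gives $0=1$, a contradiction.
\end{proof}

The next lemma handles alternative (ii) of Theorem~\ref{thm:alt}; compare
\cite{et,lin}.

\begin{lemma}
\label{lem:both}
If an admissible field is transverse to a positive contact structure $\xi_+$
and to a negative one $\xi_-$, then $c(\xi_+)$ is not in the image of $U$.
\end{lemma}

\begin{proof}
Choose contact forms $\gamma_\pm$ that are positive on the field, and write
$\omega=d\beta_0$. Let $\gamma_t$ interpolate convexly from $\gamma_-$ to
$\gamma_+$ over a very short interval around $t=0$. Put
$\beta_t=\beta_0+\int_0^t\gamma_\sigma\,d\sigma$. Then
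$\gamma_t\wedge d\beta_t>0$ on $Y$ for every $t$. So for large $T$, the forms
$\beta_t$ make $[-T,T]\times Y$ a Liouville domain, with boundary
$(Y,\xi_+)\sqcup(-Y,\xi_-)$ up to isotopy. Its cobordism map $\Phi$ to $\Z/2$
sends the empty set to $1$ \cite{cc2}. Moving the base point from one boundary
component to the other gives $\Phi\circ(U\otimes1)=\Phi\circ(1\otimes U)$. If
$c(\xi_+)=U\mathfrak{x}$, then
$1=\Phi(\mathfrak{x}\otimes Uc(\xi_-))=0$, because $U$ kills the empty set.
\end{proof}

\subsection{Bounds on genus and linking}

Let $\mc{A}$ be the finite set of nullhomologous orbit sets of $\lambda_+$ with
action less than $A$. Write $C_a=C\cap\{s=a\}$.

\begin{lemma}
\label{lem:bounds}
There are $g$ and $N$, depending only on $\lambda_+$ and $A$, with the
following properties.
\begin{description}
\item{(a)} A curve as in Proposition~\ref{prop:tip} with nonnegative Fredholm
index has genus at most $g$.
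\item{(b)} Let $C$ and $C'$ be simple $J$-holomorphic curves in $\{s\ge a\}$
with no common component, asymptotic to elements of $\mc{A}$, and with disjoint
boundaries $C_a$ and $C'_a$. Then $\lk(C_a,C'_a)\le N$.
\end{description}
\end{lemma}

\begin{proof}
(a) We use the notation of \cite{ir}. Let $\Theta\in\mc{A}$ be the orbit set of
$C$. By \cite[Thm.\ 4.15]{ir}, $I(C)\ge\op{ind}(C)\ge0$. So by
\cite[Cor.\ 6.10]{ir},
\[
-\chi(C)\le J_0(C)\le I(C)+J_0(C)=2Q_\tau(C)+\mu_\tau(\Theta)+\mu'_\tau(\Theta).
\]
Since $[\Theta]=0$, the number $Q_\tau(C)$ does not depend on the relative
homology class of $C$ \cite[\S2.7]{ir}. So the right side depends only on
$\Theta$.

(b) By positivity of intersections, $\lk(C_a,C'_a)\le\lk(C_b,C'_b)$ for large
$b$. The latter is a constant determined by the two orbit sets, plus the
linking numbers $\ell_\tau$ of the asymptotic braids around their common
orbits. These are bounded above in terms of Conley--Zehnder indices by
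\cite[Lem.\ 4.17]{ir}.
\end{proof}

\section{A covering lemma}
\label{sec:cover}

Fix a $1$-form $\gamma$ with $\gamma(X)=1$ and $\gamma=dx$ on $O_3$. Fix a
Hermitian structure on $\ker\gamma$ that is compatible with the orientation and
is standard in the coordinate $z$ or $\bar z$ on $O_3$. For an admissible field
$R$, let $J_R$ be the $\R$-invariant almost complex structure on $\R\times Y$
that extends this one and sends $\partial_s$ to $R$. Outside $\R\times O_1$ it
does not depend on $R$. The area form of a $J_R$-holomorphic curve is the sum
of two nonnegative terms. One is the {\bf vertical} part $ds\wedge\gamma$. The
other is the {\bf horizontal} part, obtained by projecting to $\ker\gamma$
along $\partial_s$ and $R$.

\begin{lemma}
\label{lem:cover}
Given $g$, there are $L_0$ and finitely many flow boxes for $X$ in
$Y\setminus\overline{O}_1$ with the following property. Let $R$ be any
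admissible field and let $L\ge L_0$. Let $u:\Sigma\to[0,L]\times Y$ be a
compact $J_R$-holomorphic curve with no closed or constant components, and with
boundary in $\{s=L\}$. Suppose that
\[
\min(s\circ u)=0,\qquad \op{genus}(\Sigma)\le g,\qquad \op{area}(u)\le e^{L/2}.
\]
Then for one of the flow boxes, the projection of $u(\Sigma)$ to $Y$ meets
every flow line of the box.
\end{lemma}

\begin{proof}
Let $Y_0=Y\setminus O_2$. Choose finitely many flow boxes
$Q\subset Y\setminus\overline{O}_1$ with square bases, and smaller boxes
$Q'\subset\Int Q$ that cover $Y_0$. Let $k$ be a large integer. The boxes in
the statement are those lying over the cells of a grid of mesh $1/(2k)$ in the
bases of the boxes $Q$. Suppose that the conclusion fails for $u$. Below, $C$
denotes constants independent of $R$, $u$, $L$, $k$ and $g$.

{\em Step 1: counting faces.} Let $\pi:\R\times Q\to\R^2$ be the projection to
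the base. Its fibers are holomorphic. So wherever $d(\pi u)$ is nonzero it
preserves orientation, and its Jacobian is comparable to the horizontal area
form. We claim that for $a\le L-2$,
\begin{equation}
\label{eqn:ahlfors}
k^2\int_{u^{-1}([0,a]\times Q')}\op{Jac}(\pi u)\ \le\
Ck\,\op{area}\big(u^{-1}([0,a+1]\times Q)\big)+2g.
\end{equation}
Write $\mc{H}$ for the integral on the left and $\mc{E}$ for the area on the
right.

Choose a smooth function $f$ on $\R\times Q$ with $|df|\le C$, such that
$f\le0$ on $[0,a]\times Q'$, and $f\ge1$ near $\R\times\partial Q$ and on
$\{s\ge a+1\}$. Take $t\in(0,1/2)$ and a translate of the grid of mesh $1/k$.
Let $\Gamma\subset\Sigma$ be the preimage of the grid lines within
$\{f\le t\}$. For almost every choice, $\Gamma$ is a finite graph with $v$
vertices of valence four and $e$ vertices of valence one. By the area formula,
averaging over the choices gives mean at least $k^2\mc{H}$ for $v$, and mean at
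most $Ck\mc{E}$ for $e$. Fix a choice with
$v-\frac32e\ge k^2\mc{H}-Ck\mc{E}$.

Discard the components of $\Sigma$ that miss $\Gamma$, and cap off the others
with discs. The resulting closed surface has Euler characteristic at least
$-2g$, while $\chi(\Gamma)=-v+e/2$. So at least $v-e/2-2g$ of the complementary
faces are discs. At least $v-\frac32e-2g$ of these are not adjacent to a vertex
of valence one. Let $F$ be such a face. Its boundary turns left at every
vertex, so $\pi u$ wraps it around one grid square with positive degree.

If $F$ were mapped into $\{f<1\}$, then $\pi u(F)$ would cover this square. The
square contains a cell of the fixed finer grid, so this contradicts our
assumption. Hence $F$ contains a point where $f=3/4$. By the monotonicity
lemma, $F$ has area at least $1/C$ in $\{1/2<f<1\}$. There are thus at most
$C\mc{E}$ such faces, and \eqref{eqn:ahlfors} follows.

{\em Step 2: weighted areas.} Weight all areas by $e^{-s}$. Let $E$ and $H$ be
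the total and the horizontal weighted area over $Y_0$. Let $E_1$ be the total
weighted area over the union of the boxes $Q$. Let $V$ be the vertical weighted
area of the whole curve. Cutting off the weight near $s=L$ causes errors of at
most $Ce^{-L/2}$. Up to such errors we claim that
\begin{align}
H&\le C(E_1+g)/k,\label{eqn:1}\\
V&\le C\sqrt{HE},\label{eqn:2}\\
E_1&\le C(E+V).\label{eqn:3}
\end{align}

To get \eqref{eqn:1}, multiply \eqref{eqn:ahlfors} by $e^{-a}$ and sum over the
positive integers $a\le L-2$ and over the boxes.

For \eqref{eqn:2}, Stokes's theorem gives $V=\int e^{-s}u^*d\gamma$. The form
$d\gamma$ is supported in $Y_0$ and vanishes on the plane spanned by
$\partial_s$ and $X$. So \eqref{eqn:2} follows from the Cauchy--Schwarz
inequality.

For \eqref{eqn:3}, note that $s\circ u$ is harmonic over $O_3$, since
$ds\circ J_R=-dx$ there. Over $O_3\setminus O_1$, all the coordinates of $u$
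are harmonic. Choose a smooth function $\psi$, compactly supported in $O_3$,
that vanishes on $\overline{O}_1$ and has positive definite Hessian on
$\overline{O}_2\setminus\overline{O}_1$. Green's formula gives
\[
\int e^{-s}\Delta(\psi\circ u)=\int(\psi\circ u)\,e^{-s}|d(s\circ u)|^2\le CV.
\]
The Laplacian on the left is nonnegative over $O_2$. It dominates a positive
multiple of the area form over each compact subset of
$\overline{O}_2\setminus\overline{O}_1$. Over $Y_0$ it is at least $-C$ times
the area form. This proves \eqref{eqn:3}.

Finally, the minimum principle over $O_3$ shows that $s\circ u$ attains the
value $0$ at a point over $Y_0$. So $E\ge1/C$ by monotonicity. Combining this
with \eqref{eqn:1}--\eqref{eqn:3} and with $E\le H+V$, we obtain for $k>g$ that
\[
E+V\le C\left(\frac{1+g}{k}+e^{-L/2}\right)^{1/2}(E+V).
\]
This is impossible when $k$ and $L$ are large.
\end{proof}

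\section{Proofs of the main results}
\label{sec:proof}

\subsection{A fixed positive end}

\begin{lemma}
\label{lem:top}
Let $\xi$ be a positive contact structure transverse to $X$. If $\epsilon$ is
small, then every $\epsilon$-admissible field is transverse to some contact
structure isotopic to $\xi$.
\end{lemma}

\begin{proof}
Write $z=re^{i\phi}$. Near the origin, let $x'$ be the function that equals $x$
on $\{z=0\}$ and is constant along the Legendrian lifts of radial lines. Then
$x'-x$ and its $x$-derivative are $O(r)$. So cutting off $x'-x$ in a thin
cylinder gives an isotopy along the flow lines, after which $\xi$ is the kernel
of $dx+a(r,\phi,x)\,d\phi$ near the origin. With the appropriate sign of
$\phi$, the contact condition is $a_r/r>0$, and $a=0$ for $r=0$.

Let $\chi(r,x)$ be a cutoff supported in this region, equal to $1$ on
$O_\epsilon$, and nonincreasing in $r$. For $0\le t<1$ the form
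$dx+(1-t\chi)a\,d\phi$ is contact and positive on $X$. As $t\to1$ it converges
to $dx$ on $O_\epsilon$. So it is eventually positive on any given
$\epsilon$-admissible field. Gray's theorem finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose that both (a) and (b) fail. By Lemma~\ref{lem:both}, alternative (ii)
of Theorem~\ref{thm:alt} never occurs. For each orientation of $Y$ for which
there is a positive contact structure transverse to $X$, fix one such
structure. Its contact class is in the image of $U$. So
Proposition~\ref{prop:tip} and Lemma~\ref{lem:bounds} provide $\lambda_+$, $A$,
$g$ and $N$. If there are two sets of constants, use the larger $g$ and $N$.

Choose $\epsilon$ so small that Theorem~\ref{thm:alt} and Lemma~\ref{lem:top}
apply. By Lemma~\ref{lem:long} we may also require:
\begin{quote}
$(*)$ Every closed orbit of every $\epsilon$-admissible field contains more
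than $N$ flow lines of each box in Lemma~\ref{lem:cover}.
\end{quote}
Let $\lambda$ be the contact form given by Theorem~\ref{thm:alt}(i), and let
$R$ be its admissible field. Orient $Y$ by $\lambda$. Since $\lambda(X)>0$, we
have fixed a structure $\xi$ for this orientation.

\medskip
{\em Step 1: the cobordism.} By Lemma~\ref{lem:top}, there is a contact form
$\lambda'$ with $\lambda'(R)>0$ whose kernel is isotopic to $\xi$. We have
$\lambda'\wedge(d\lambda+t\,d\lambda')>0$ for $t\ge0$. So for large $T$, the
form $\lambda+t\lambda'$ on $[0,T]\times Y$ defines an exact cobordism. Its
negative end is $\lambda$, and its positive end is a contact form whose kernel
is isotopic to $\xi$. Rescale by a small constant and attach a piece of the
symplectization of $\xi$. We obtain $W=\R\times Y$ with positive end
$\lambda_+$, and with negative end $\{s\le0\}$ modeled on the rescaled form,
which we still call $\lambda$. Fix a compatible $J$ that is cylindrical on the
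ends.

\medskip
{\em Step 2: a closed orbit.} Proposition~\ref{prop:tip} gives $J$-holomorphic
curves $C'_n$ with lowest point at $s=-2n^2$. By Stokes's theorem, their slices
in $\{s\le0\}$ have $\lambda$-length at most $A$, and the integral of
$d\lambda$ over this region is at most $A$. So there is an interval
$[s_n-n,s_n+n]\subset[-2n^2,0]$ over which this integral is at most $A/n$.
Translate by $-s_n$. By Gromov compactness for currents
\cite[Prop.\ 3.3]{tcur}, a subsequence converges on compact sets, both as
currents and as sets. The limit is nonempty and $d\lambda$ vanishes on it. It
is therefore $\R\times K$, where $K$ is a nonempty union of closed orbits of
$R$ with positive multiplicities. Being homologous to a slice of $C_n'$, the
cycle $K$ is nullhomologous. From now on, $s$ denotes the translated coordinate.

\medskip
{\em Step 3: inserting a neck.} Fix a large $L$. Choose a compactly supported
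$h(s)$ with $h'=1$ on $[-1,L+1]$, with $h'\le1$, and with $\min h'$ so close to
zero that
\[
\gamma_s=\lambda+h'(s)(\gamma-\lambda)
\]
is positive on $R$ for all $s$. Choose complex structures $j_s$ on
$\ker\gamma_s$, compatible with the orientation, that agree with $J_R$ on
$[-1,L+1]$ and with $J$ where $|s|$ is large. Let $I$ be a compact interval
outside of which $h=0$ and $j_s=J$.

Let $\delta_n\to0$ be positive. On the negative end of $W$ replace the
Liouville form by
\[
\beta_s=f_n(s)\lambda+f_n(0)\,\delta_n\,h(s)(\gamma-\lambda).
\]
Here $f_n>0$ and $f_n'>0$. We require that $f_n=f_n(0)(1+\delta_ns)$ on $I$,
that $f_n$ is the original exponential near the top of the negative end, and
that $f_n$ is a multiple of $e^s$ far below. On $I$, the form
$\partial_s\beta_s$ is a positive multiple of $\gamma_s$. For large $n$ this is
again an exact cobordism. Define $J_n$ over $I$ to be $j_s$ on $\ker\gamma_s$,
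and to send $\partial_s$ to the vector in the kernel of $d_Y\beta_s$ on which
$\gamma_s=1$. Elsewhere put $J_n=J$. Then $J_n$ is compatible with the new
symplectic form. Perturb it generically in $\{0<s<1\}$, by an amount tending to
zero. The $J_n$ converge smoothly on compact sets to a structure $J_\infty$.
This structure sends $\partial_s$ to a positive multiple of $R$ everywhere, and
equals $J_R$ on $[-1,L+1]\times Y$.

Proposition~\ref{prop:tip} gives $J_n$-holomorphic curves $C_n$ with lowest
point at $s=0$. They are simple and pass through the region where $J_n$ is
generic, so their Fredholm indices are nonnegative. By
Lemma~\ref{lem:bounds}(a) they have genus at most $g$. Their slices above $I$
in the negative end have $\lambda$-length at most $A$. For large $m$, the exact
form $d(e^{s/m}\lambda)$ tames $J_\infty$, and hence tames $J_n$ for large $n$.
So the areas of the $C_n$ are bounded on compact sets.

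Fish's compactness theorem \cite{fish} states that holomorphic curves of
bounded area and genus, with boundary outside a given compact region, have a
subsequence that Gromov converges in a slightly smaller region. Apply it on a
region extending well above $I$. Let $C$ be the limit, normalized and without
its constant components. It has genus at most $g$ and lowest point at $s=0$. By
exactness it has no closed component.

The form $d\lambda$ is nonnegative on $C$. So its integral, and the
$\lambda$-length of each slice of $C$, are at most $A$. Also
$ds\wedge\lambda+m_0\,d\lambda$ tames $J_R$ for some $m_0$ independent of $L$.
Hence the area of $C\cap\{s\le L\}$ is $O(L)$, with a constant that depends on
$\lambda$ but not on $L$. For large $L$ we can therefore apply
Lemma~\ref{lem:cover}, cutting $C$ at a regular level in $[L,L+1]$. By $(*)$,
the curve $C$ meets $\R\times K$ in more than $N$ points of $\{s\le L+1\}$.

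\medskip
{\em Step 4: the contradiction.} The surface $\R\times K$ is
$J_\infty$-holomorphic. It contains no component of $C$, because $s$ is bounded
below on $C$. So the intersections are isolated and positive. Choose a generic
level $a$ above $I$ at which $C$ misses $K$. Then $\lk(C_a,K)>N$.

For large $n$, the slice $(C'_n)_a$ lies in a thin tubular neighborhood of $K$
and is homologous there to $K$. The slice $(C_n)_a$ lies outside this
neighborhood and is homologous there to $C_a$. Hence
\[
\lk\big((C_n)_a,(C'_n)_a\big)=\lk(C_a,K)>N.
\]
On $\{s\ge a\}$ both curves are $J$-holomorphic. Since each curve is connected,
every component of its part in $\{s\ge a\}$ reaches the level $a$. The two
slices are disjoint, so these parts have no common component. This contradicts
Lemma~\ref{lem:bounds}(b), and Theorem~\ref{thm:main} is proved. \qed

\subsection{Proofs of the corollaries}

The map $U$ is invertible on $\overline{HM}$. So the cokernel of $U$ on
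$\check{HM}(-Y)$ is a quotient of the reduced Floer homology, which is
finite-dimensional \cite{km}.

\begin{proof}[Proof of Corollary~\ref{cor:L}]
An L-space does not fiber over the circle, and $U$ is surjective for both of
its orientations. So neither conclusion of Theorem~\ref{thm:main} can hold.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
A suspension is transverse to a taut foliation. For these flows, (a) follows
from \cite{kmc} and (b) from \cite{norm}. For any other minimal flow, take
$\xi$ as in Theorem~\ref{thm:main}(b). By \cite[Thm.\ 3.1]{ir}, the absolute
grading of $c(\xi)$ is the homotopy class of $\xi$, and Taubes's isomorphism
respects this grading \cite{cg}. For each orientation of $Y$, the cokernel of
$U$ is nonzero in only finitely many gradings. This proves (a). Moreover the
Floer homology is nonzero in the spin-c structure of $\xi$, whose first Chern
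class is $\pm e(TY/\R X)$. So (b) is the adjunction inequality of \cite{km}.
\end{proof}

\end{document}
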